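# The MeatAxe in matrix multiplication time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The MeatAxe decomposes a module given by $k$ matrices of size $n$ over a finite field. Its analyses assume a supply of uniformly random elements of the algebra that the matrices generate, and no comparably fast way of producing such elements has been proved to work. We remove this assumption and also break the cubic barrier. A Las Vegas algorithm computes a full composition series from the generators alone in $\tilde O(kn^\omega+n\log q)$ operations in $\mathbb F_q$. We also sample the algebra exactly uniformly modulo its radical, and we decide equivalence of weighted automata and minimize them in $\tilde O(kn^\omega)$ operations over any field.

## 1. Introduction

Let $F$ be a field and let $A$ be the unital algebra generated by $M_1,\dots,M_k\in\mathrm{Mat}_n(F)$, where $k\ge1$ and $n\ge2$. Let $J$ be its Jacobson radical, and let $V=F^n$ be the right $A$-module of row vectors. Fix $2<\omega\le3$ such that $n\times n$ matrices can be multiplied in $O(n^\omega)$ operations. We count field operations, including random choices of field elements. The notation $\tilde O$ hides powers of $\log n$, or of $\log(n/\varepsilon)$ when an error probability $\varepsilon$ is present.

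### Previous results

Rónyai [R] showed that submodules over finite fields can be found in randomized polynomial time. His method needs no assumption, but it works with a basis of $A$, which may have $n^4$ entries. Its cost is assessed in [B] as at best $O(kn^6)$.

The method used in practice is Parker's MeatAxe [P], in the form due to Holt and Rees [HR] and completed by Ivanyos and Lux [IL]. One trial costs $O(kn^3)$ operations, plus factoring a polynomial and evaluating a factor at a matrix. A successful trial gives one submodule or a proof of irreducibility. Glasby and Praeger [GP] showed that all but an exponentially small proportion of matrices have a cyclic primary component, which is what the irreducibility test needs. Corr and Praeger [CP] estimated the proportion in proper irreducible subalgebras. Eberly and Giesbrecht [EG] compute primitive idempotents, and Wedderburn decompositions of semisimple algebras, for roughly the cost of linear algebra and factoring. Ivanyos [I] treats the radical.

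All these fast algorithms are analysed under the assumption that random elements of $A$ are available. Implementations substitute a heuristic: they append a few products to the generators and take random linear combinations. To my knowledge, it has remained open whether even a near-cubic bound for irreducibility testing holds without the assumption.

A second obstacle is *spinning*, that is, computing the submodule generated by a subspace. For $k=1$ this takes $\tilde O(n^\omega)$ operations [KG, NPV]. For $k\ge2$ the best bound I know for general inputs is $O(kn^3)$. The same cubic bound is the state of the art for equivalence and minimization of weighted automata; see [K] and, for a 2026 account, [CPRM].

### New results

**Theorem 1.** Let $F=\mathbb F_q$. There is a Las Vegas algorithm which, given only $M_1,\dots,M_k$, computes a composition series of $V$ in an expected $\tilde O(kn^\omega+n\log q)$ operations. In particular, it decides irreducibility within this bound.

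The output is a basis in which the generators are block triangular with irreducible diagonal blocks. The theorem is new even for $\omega=3$.

**Theorem 2.** Let $F=\mathbb F_q$ and $0<\varepsilon<1/2$. After randomized preprocessing costing $\tilde O(kn^\omega)$, one can generate independent random elements of $A$ at cost $\tilde O(n^\omega)$ each. With probability at least $1-\varepsilon$ over the preprocessing, their images in $A/J$ are exactly uniform.

So if $V$ is semisimple, the elements are exactly uniform in $A$. We do not claim uniformity in $A$ when $J\ne0$, and we do not need it.

**Theorem 3.** Over any field, the submodule generated by a given subspace of $V$ can be computed by a Las Vegas algorithm in an expected $\tilde O(kn^\omega)$ operations. The same bound holds for deciding equivalence of, and for minimizing, weighted automata with at most $n$ states over $k$ letters.

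The logarithmic factors have not been optimized, and no practical speedup is claimed.

### Method

We follow Glasby and Praeger in examining a matrix one primary component at a time. They use primary components to analyse a matrix that is already random. We also use them to *produce* randomness. Each primary component of a known element can carry its own independent random parameters, and all components can be processed together. This doubles the number of components on each simple module at each step (§4). Their counting argument then controls the splitting of idempotents (§5), and a cyclic primary component certifies each composition factor (§7).

The other main ingredient is that $O(\log^2n)$ random products make the length of any generating set logarithmic (§3). Without added generators the length can be linear in $n$, and the known general upper bounds are of order $n\log n$ [Sh, Sp].

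## 2. Conventions

We use the following standard algorithms.

- Echelon forms, kernels and inverses cost $O(n^\omega)$.
- The Frobenius form of a matrix, with a transformation matrix, can be computed deterministically in $\tilde O(n^\omega)$ operations [St].
- Multiplying polynomials of degree at most $n$, or reducing one modulo several polynomials of total degree at most $n$, costs $\tilde O(n)$ [GG].
- Factoring a polynomial of degree $n$ over $\mathbb F_q$ takes an expected $\tilde O(n^2+n\log q)$ operations [GS].

Consequently, bases of all primary components of a matrix over $\mathbb F_q$ cost $\tilde O(n^\omega+n\log q)$. Indeed, if $f^u$ exactly divides $g$, the $f$-primary component of $F[x]/(g)$ has basis $x^jg/f^u$, $0\le j<u\deg f$.

**Probability.** "With high probability" (w.h.p.) means with probability at least $1-\varepsilon$, for any prescribed $\varepsilon$. Our algorithms rely on $n^{O(1)}$ such events, so a union bound and a rescaling of $\varepsilon$ make all of them hold together.

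**Scalars.** Let $C$ be a sufficiently large absolute constant. If $F$ is finite, let $K$ be its smallest extension with at least $(n/\varepsilon)^C$ elements, and draw random parameters uniformly from $K$. If $F$ is infinite, let $K=F$ and draw them from a fixed finite subset of at least that size. The degree $r=[K:F]$ is $O(\log(n/\varepsilon))$, so constructing and using $K$ costs only logarithmic factors. By the Schwartz–Zippel lemma, a nonzero polynomial of degree $n^{O(1)}$ over any extension of $K$ is w.h.p. nonzero at random parameters.

Write $U_K=U\otimes_FK$, and fix an $F$-basis $\beta_1,\dots,\beta_r$ of $K$. Each $y\in U_K$ is uniquely $\sum\beta_iy^{(i)}$ with $y^{(i)}\in U$. We call the $y^{(i)}$ its *coordinates*. Inclusions between $F$-subspaces can be checked after extending scalars.

**Families.** For subspaces $U,U'\subseteq A$, the product $UU'$ is the span of all products of their elements. A *family for $U$* is a polynomial $y(\xi)$ in commuting variables whose coefficients lie in $U$ and span it. A *sample* of the family is its value in $U_K$ at random parameters.

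If $u_1,\dots,u_m$ span $U$, then $\sum\xi_iu_i$ is a family for $U$. The product of families for $U$ and $U'$, in disjoint variables, is a family for $UU'$. All our families have degree $O(\log n)$. Hence a fixed nonzero linear functional on $U$, even over an extension field, is w.h.p. nonzero on a sample.

Throughout, $t$ is the least integer with $2^t>n^2$, and $\ell=12t$.

## 3. Shortening a generating set

The next lemma is a form of rank concentration, an idea from polynomial identity testing [ASS, FSS]. We give a direct proof.

**Lemma 4.** Let $y_1,\dots,y_b$ be independent samples of a family for $U\subseteq A$, where $t\le b\le2t$. For $T\subseteq\{1,\dots,b\}$, let $U_T$ be the ordered product of $b$ subspaces whose $i$th factor is $U_K$ if $i\in T$, and $Ky_i$ otherwise. Then w.h.p.
$$U_K^{\,b}=\sum_{|T|<t}U_T .$$
In particular, taking $b=t$, w.h.p. the ideal of $A$ generated by the coordinates of $y_1,\dots,y_t$ contains $U^t$.

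*Proof.* First take $y_i=y(\xi_i)$ for disjoint tuples of indeterminates $\xi_i$, and work over $\Lambda=F(\xi_1,\dots,\xi_b)$ in place of $K$. We claim that if $|T|\ge t$, then
$$U_T\subseteq H:=\sum_{R\subsetneq T}U_R.$$

Introduce new tuples $\eta_i$ for $i\in T$. For $R\subseteq T$, let $p_R$ be the ordered product whose $i$th factor is $y(\eta_i)$ for $i\in R$, and $y(\xi_i)$ otherwise. Since $2^{|T|}>\dim A$, there is a linear relation $\sum c_Rp_R=0$ over $\Lambda(\eta)$ with some $c_{R_0}\ne0$.

Apply the field automorphism that interchanges $\xi_i$ and $\eta_i$ for all $i\in T\setminus R_0$. It permutes the $p_R$ and sends $p_{R_0}$ to $p_T$. So $p_T$ is a linear combination of the $p_R$ with $R\subsetneq T$, and it lies in $H\otimes_\Lambda\Lambda(\eta)$. Therefore all coefficients of $p_T$, as a polynomial in $\eta$, lie in $H$. These coefficients span $U_T$, which proves the claim.

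Repeated use of the claim gives the asserted equality over $\Lambda$. Its right side is spanned by vectors whose entries are polynomials of degree $O(b\log n)$ in the $\xi_i$. Some minor of order $\dim U^b\le n^2$ formed from these vectors is nonzero, and w.h.p. it stays nonzero at random parameters. The right side is always contained in the left, so equality follows.

If $b=t$, every summand has at least one factor $Ky_i$. This gives the last assertion. ∎

**Proposition 5.** In $\tilde O(kn^\omega)$ operations, using $6t^2$ matrix products over $K$, one can compute $s_1,\dots,s_m\in A$ with $m\le k+1+6t^2r$ whose span $S$ contains $1$ and w.h.p. satisfies $S^\ell=A$.

*Proof.* Start with the list $1,M_1,\dots,M_k$, and let $S_0$ be its span. The powers of $S_0$ increase strictly until they reach $A$, so $S_0^{n^2}=A$.

Given a list spanning $S_j$, form $2t$ independent products of two random linear combinations of the list. Append their coordinates, and call the new span $S_{j+1}$. These products are samples of a family for $S_j^2$. Apply Lemma 4 with $U=S_j^2$ and $b=2t$. Each $U_T$ lies in $(S_{j+1})_K^{2t+|T|}$, so w.h.p.
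$$S_j^{4t}\subseteq S_{j+1}^{3t}.$$

Thus $S_j^{L}=A$ implies $S_{j+1}^{L'}=A$, where $L'=3t\lceil L/(4t)\rceil\le\frac34L+3t$. After $3t$ rounds the exponent is at most $(3/4)^{3t}n^2+12t<1+12t$. ∎

**Proof of Theorem 3.** Starting from the given subspace $U$, repeat $\ell$ times the step $U\leftarrow\sum_aUs_a$, extracting a basis each time. This costs $O(\ell mn^\omega)$. The result always lies between $U$ and $UA$, and w.h.p. equals $UA$. Test it for invariance under the $M_i$, and start again if the test fails.

Two weighted automata are equivalent exactly when, in their difference automaton, the submodule generated by the initial vector is orthogonal to the final vector. A minimal automaton is obtained by restricting to the submodule generated by the initial vector, and then doing the transposed operation with the final vector [K, §§2–3]. These tasks need at most two spins and $O(kn^\omega)$ further operations. ∎

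From now on $F=\mathbb F_q$. We fix a list with $S^\ell=A$ and put
$$y(\xi)=\prod_{h=1}^{\ell}\Big(\sum_{a=1}^m\xi_{h,a}s_a\Big).\tag{1}$$
This is a family for $A$. The same list lets us spin in any subquotient of $V$, or in its dual, in $\tilde O(kn^\omega)$ operations.

## 4. Producing uniform elements

A sample of (1) avoids any fixed hyperplane w.h.p., but it may be far from uniform. We first construct an element with distinct eigenvalues on the simple modules. Let $\Omega$ be an algebraic closure of $K$.

**Lemma 6.** Given $X,Y\in\mathrm{Mat}_n(K)$ and $c_{ij}\in K$ for $0\le i,j<n$, one can compute $\sum c_{ij}X^iYX^j$ in $\tilde O(n^\omega)$ operations. In particular, a polynomial of degree less than $n$ can be evaluated at $X$ at this cost.

*Proof.* The matrices $X$ and $X^{\mathsf T}$ have the same Frobenius form $D$, with companion blocks for polynomials $f_1,f_2,\dots$. Separate changes of basis on the left and right reduce the task to computing $\sum c_{ij}(D^{\mathsf T})^iY'D^j$.

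Identify the $(a,b)$ block of $Y'$ with an element of $K[u,v]/(f_a(u),f_b(v))$. The operation multiplies this element by $c(u,v)=\sum c_{ij}u^iv^j$. We find all the residues of $c$ by reducing first in $u$ and then in $v$. This takes $2n$ simultaneous univariate reductions, at total cost $\tilde O(n^2)$. The block multiplications cost $\sum_{a,b}\tilde O(\deg f_a\deg f_b)=\tilde O(n^2)$. ∎

We need the following standard perturbation fact.

**(P)** Write $X\in\mathrm{Mat}_c(\Omega)$ as $\bigoplus X_\lambda$ according to its generalized eigenspaces. Let $z,z'$ be matrices with diagonal blocks $z_\lambda,z'_\lambda$. Over $\Omega[[\alpha,\beta]]$, the matrix $X+\alpha z+\beta z'$ is conjugate to $\bigoplus B_\lambda$, where
$$B_\lambda\equiv X_\lambda+\alpha z_\lambda+\beta z'_\lambda\pmod{(\alpha,\beta)^2},$$
and different $B_\lambda$ have no common eigenvalue.

To see this, note that $H\mapsto HX-XH$ is invertible on block off-diagonal matrices. So the off-diagonal terms of degree $j=1,2,\dots$ can be removed successively, by conjugating with $1+H$ where $H$ is off-diagonal and homogeneous of degree $j$. This changes the diagonal blocks only in degrees above $j$. The characteristic polynomials of two different blocks have a resultant with nonzero constant term.

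By the Nullstellensatz, the list of eigenvalue multiplicities for indeterminate $\alpha,\beta$ also occurs for some $\alpha,\beta\in\Omega$.

Let $\nu(X)$ be the number of distinct eigenvalues of $X$ whose algebraic multiplicity is not divisible by the characteristic $p$. The Vandermonde factorization of the matrix of power sums gives
$$\nu(X)=\operatorname{rank}\big(\operatorname{tr}X^{i+j}\big)_{0\le i,j<c}.\tag{2}$$

**Lemma 7.** Suppose that each of the sets $Z_1,\dots,Z_{3s}$ spans $\mathrm{Mat}_c(\Omega)$. Then there are $z_i\in Z_i$ and $\alpha_i\in\Omega$ with $\nu(\sum\alpha_iz_i)\ge\min(c,s)$.

*Proof.* It suffices to show that if $\nu(X)<c$, then at most three further summands increase $\nu$. Unused summands get coefficient zero. In (P), a block contributes at least one to $\nu$ if its size is prime to $p$, or if its trace is nonzero. In particular, a generic perturbation does not decrease $\nu$.

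*Case (a): some $X_\lambda$ has size divisible by $p$.* Choose $z$ from the next spanning set with $\operatorname{tr}z_\lambda\ne0$, and take $z'=0$. Then $\operatorname{tr}B_\lambda\ne0$, so one summand increases $\nu$.

*Case (b): all sizes are prime to $p$.* Some $X_\lambda$ has size $\mu\ge2$. On $\mathrm{Mat}_\mu(\Omega)$ consider the quadratic form
$$\psi(u)=\sigma_2(u)-\kappa(\operatorname{tr}u)^2,\qquad\kappa=\tbinom\mu2\mu^{-2},$$
where $\sigma_2$ is the second elementary symmetric function of the eigenvalues. It vanishes on every matrix with a single eigenvalue, over any extension field. Its polarization is
$$\langle u,v\rangle=(1-2\kappa)\operatorname{tr}u\operatorname{tr}v-\operatorname{tr}(uv).$$
This bilinear form is nonzero, because the form $\operatorname{tr}(uv)$ has rank $\mu^2>1$.

Put $N=X_\lambda-\lambda$. If $N\ne0$, the coefficient of $\alpha$ in $\psi(B_\lambda-\lambda)$ is $-\operatorname{tr}(Nz_\lambda)$. If $N=0$, the coefficient of $\alpha\beta$ is $\langle z_\lambda,z'_\lambda\rangle$. In either case we can choose $z,z'$ from the next two spanning sets to make that coefficient nonzero.

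Then $B_\lambda$ has at least two eigenvalues, so the new matrix has more than $\nu(X)$ distinct eigenvalues. Either $\nu$ has increased, or case (a) now applies and a third summand increases it. ∎

Let $L_1,L_2,\dots$ represent the simple modules of $A_\Omega=A\otimes\Omega$. Each is a composition factor of the faithful module $V\otimes\Omega$, so $\sum\dim L_i\le n$. Since $F$ is perfect,
$$A_\Omega/J_\Omega\cong\prod_i\operatorname{End}_\Omega(L_i).\tag{3}$$

**Proposition 8.** In $\tilde O(kn^\omega)$ operations one can compute $X\in A_K$ which w.h.p. has no repeated eigenvalue on $\bigoplus_iL_i$.

*Proof.* We describe a round that replaces $X\in A_K$ by $X'\in A_K$. Choose independent random polynomials $g_{h,a},g'_{h,a}\in K[x]$ of degree less than $n$. Put $P_0=R_0=1$ and
$$P_h=\sum_{a=1}^m g_{h,a}(X)\,P_{h-1}\,s_a,\qquad R_h=\sum_{a=1}^m s_a\,R_{h-1}\,g'_{h,a}(X)\qquad(1\le h\le\ell).$$
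Let $X'$ be the sum of six independent copies of $R_\ell P_\ell$. By Lemma 6, a round costs $\tilde O(kn^\omega)$.

Fix $L=L_i$, of dimension $c$, and suppose $X$ has $s$ distinct eigenvalues on $L$. We claim that w.h.p. $\nu(X'|_L)\ge\min(c,2s)$.

The entries of $X'$ are polynomials of degree at most $2\ell$ in the random coefficients. By (2), the claim is equivalent to the nonvanishing of some minor, of degree at most $4\ell n^2$ in these coefficients. So it suffices to exhibit one successful choice of coefficients in $\Omega$.

Let $e_\lambda\in\Omega[X]$ be the projections onto the generalized eigenspaces of $X$. Each $g_{h,a}(X)$ can be made equal to any combination $\sum_\lambda\xi^\lambda_{h,a}e_\lambda$. Since the $e_\lambda$ are orthogonal idempotents, induction on $h$ then gives
$$P_\ell=\sum_\lambda e_\lambda\,y(\xi^\lambda).$$
The tuples $\xi^\lambda$ can be chosen separately for each $\lambda$, and the symmetric statement holds for $R_\ell$. Therefore $X'$ can be made equal to any sum
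$$\sum_{j=1}^6\sum_\lambda\alpha_{j,\lambda}\,u_{j,\lambda}\,e_\lambda\,v_{j,\lambda},$$
where $\alpha_{j,\lambda}\in\Omega$ and $u_{j,\lambda},v_{j,\lambda}$ are words of length $\ell$ in the $s_a$.

Such words span $A$. So for each of the $s$ values of $\lambda$ with $e_\lambda|_L\ne0$, the elements $ue_\lambda v|_L$ span a nonzero ideal of $\operatorname{End}_\Omega(L)$, hence all of it. We thus have $6s$ freely chosen summands from spanning sets, and Lemma 7 proves the claim.

Start with $X=0$. After $\lceil\log_2n\rceil$ rounds, w.h.p. $X$ has no repeated eigenvalue on any single $L_i$.

Finally, add one sample of (1) to $X$. It suffices to show that the discriminant of the characteristic polynomial of $X+y(\xi)$ on $\bigoplus L_i$ is a nonzero polynomial in $\xi$. By (P), perturbing $X$ by $\alpha z$ moves its eigenvalue $\lambda$ on $L_i$ to
$$\lambda+\alpha\operatorname{tr}(e_\lambda z|_{L_i})+O(\alpha^2).$$
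If $\lambda$ occurs on both $L_i$ and $L_j$, the two linear functionals of $z$ appearing here are different, by (3). Since $y$ is a family for $A$, some value $z$ of $y$ over $\Omega$ separates all these finitely many pairs of functionals. Then $X+\alpha z$ has distinct eigenvalues on $\bigoplus L_i$ for some $\alpha\in\Omega$. As $\alpha z$ is also a value of $y$, the discriminant is nonzero. ∎

**Proof of Theorem 2.** Compute $X$ by Proposition 8, and let $Y$ be a new sample of (1). Choose eigenbases for $X$ in the $L_i$. W.h.p. every matrix entry of $Y$ on every $L_i$ is nonzero.

Under (3), the elements $e_\lambda Ye_\mu$ then include nonzero multiples of all matrix units of all the factors. Hence the linear map
$$K^{n\times n}\to A_K/J_K,\qquad(c_{ij})\mapsto\sum c_{ij}X^iYX^j+J_K$$
is surjective, since it becomes so over $\Omega$.

Choose the $c_{ij}$ uniformly and compute the sum by Lemma 6. It is uniform modulo $J_K$, so its first coordinate is an element of $A$ that is uniform modulo $J$. ∎

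We call these outputs *$J$-uniform*. They lie in $A$ even if the preprocessing was unlucky.

## 5. Primitive idempotents

The next lemma splits off one primary component and counts, as in [GP, §5]. Part (i) is a crude bound of the kind found in [HR, GP, CP].

**Lemma 9.** Let $E=\mathbb F_Q$ have degree $\delta$ over $F$, and let $X$ be uniform in $\mathrm{Mat}_a(E)$. For monic irreducible $f\in F[x]$, let $a_f$ be the $E$-dimension of the $f$-primary component of $X$.

(i) With probability at least $1/16$, the characteristic polynomial of $X$ over $F$ has an irreducible factor of multiplicity one.

(ii) If $a\ge2$, then with probability at least $1/56$ every $a_f$ is at most $3a/4$.

(iii) If $a=1$, then $\Pr(a_f=1)\le1/2$ for each $f$.

*Proof.* Let $a/2<d\le a$, and let $g\in E[x]$ be monic irreducible of degree $d$. A matrix whose characteristic polynomial over $E$ is divisible by $g$ corresponds to a unique decomposition $E^a=U\oplus W$, a map on $U$ with characteristic polynomial $g$, and an arbitrary map on $W$. The proportion of such matrices is
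$$\frac{|\mathrm{GL}_a(E)|}{|\mathrm{GL}_d(E)|\,|\mathrm{GL}_{a-d}(E)|}\cdot\frac{|\mathrm{GL}_d(E)|}{Q^d-1}\cdot\frac{Q^{(a-d)^2}}{Q^{a^2}}
=\frac{\prod_{i=a-d+1}^a(1-Q^{-i})}{Q^d-1}\ge\frac1{4Q^d}.$$
For different $g$, of any degrees above $a/2$, these events are disjoint.

At least half of the elements of $\mathbb F_{Q^d}$ generate it over $F$. So at least $Q^d/(2d)$ of the polynomials $g$ have an irreducible norm $f\in F[x]$, of degree $\delta d>\delta a/2$. Hence, with probability at least $1/(8d)$, some irreducible $f$ has multiplicity one and $a_f=d$.

Summing over $a/2<d\le a$ gives (i). For $a\ge3$, the interval $(a/2,3a/4]$ contains at least $\max(1,(a-3)/4)\ge a/7$ integers. Summing over these gives (ii) for $a\ge3$.

An element of $E$ has at most $\delta\le Q/2$ conjugates over $F$, which gives (iii). It also shows that there are at least $Q^2/4$ unordered pairs of nonconjugate elements. Each pair is the spectrum of $Q(Q+1)$ matrices of size $2$. This gives (ii) for $a=2$. ∎

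We refine idempotents by primary decomposition, as Eberly and Giesbrecht do [EG].

**Proposition 10.** In $\tilde O(kn^\omega+n\log q)$ operations one can find orthogonal idempotents $e_i\in A$ with sum $1$ that are w.h.p. all primitive. They are represented by a basis adapted to $V=\bigoplus Ve_i$.

*Proof.* Start with the single idempotent $1$. In each round, take a $J$-uniform $X$ and compute the primary decomposition of every diagonal block $e_iXe_i$ on $Ve_i$. Replace $e_i$ by the projections onto these components. They are polynomials in $e_iXe_i$ multiplied by $e_i$, so they lie in $A$. The block sizes sum to $n$, so a round costs $\tilde O(n^\omega+n\log q)$.

For a simple $A$-module $L$, let $E_L$ be the finite field $\operatorname{End}_A(L)$. For an idempotent $e$, put
$$a_L(e)=\dim_{E_L}Le,\qquad w(e)=\sum_La_L(e),$$
summing over isomorphism types. Then $w(1)\le n$, and $e$ is primitive exactly when $w(e)=1$. Define
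$$\Phi=\sum_iw(e_i)(w(e_i)-1)=\sum_i\Big[\sum_La_L(e_i)(a_L(e_i)-1)+\sum_{L\ne L'}a_L(e_i)a_{L'}(e_i)\Big].$$

Fix $i$ and write $a_L=a_L(e_i)$. The actions of $e_iXe_i$ on the spaces $Le_i$ are independent and uniform in $\mathrm{Mat}_{a_L}(E_L)$. Let $a_{L,f}$ be the dimensions of their primary components, and put $\gamma=223/224$. Lemma 9 gives
$$\mathbb E\sum_fa_{L,f}(a_{L,f}-1)\le\gamma\,a_L(a_L-1),\qquad\mathbb E\,a_{L,f}\le\gamma\,a_L\quad\text{for each }f.$$
By independence, the second inequality gives $\mathbb E\sum_fa_{L,f}a_{L',f}\le\gamma\,a_La_{L'}$ for $L\ne L'$.

So each round multiplies the expectation of $\Phi$ by at most $\gamma$. Initially $\Phi<n^2$. After $O(\log(n/\varepsilon))$ rounds, w.h.p. $\Phi=0$. ∎

## 6. Approximating the radical

We do not compute generators for $J$. A few generators for an ideal between $J^t$ and $J$ will suffice. The use of commutators to obtain radical elements goes back to [IL].

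**Lemma 11.** In $\tilde O(kn^\omega+n\log q)$ operations one can compute a list $G\subseteq A$ of length $\tilde O(1)$ such that the ideal $I=AGA$ w.h.p. satisfies
$$J^t\subseteq I\subseteq J.$$
Moreover, if a left or right module $Z$ is fixed in advance and is not annihilated by $J$, then w.h.p. it is not annihilated by $I$.

*Proof.* **Step 1: a basic idempotent.** Each $e_i$ from Proposition 10 is nonzero on exactly one simple module, which we call its type. Let $X$ be $J$-uniform and let $i\ne j$.

If $e_i$ and $e_j$ have the same type, then $e_iXe_j$ and $e_jXe_i$ are both nonzero modulo $J$ with probability at least $1/4$. In that case their two products are units of the local algebras $e_iAe_i$ and $e_jAe_j$. So both blocks are square and invertible. If the types differ, both blocks lie in $J$. Their product is then nilpotent, so they cannot both be invertible.

Testing all pairs on $O(\log(n/\varepsilon))$ elements $X$ therefore sorts the $e_i$ by type, w.h.p. With $n_i=\dim Ve_i$, the tests for one $X$ cost $O(\sum_{i,j}n_in_jn^{\omega-2})=O(n^\omega)$.

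Let $e$ be the sum of one $e_i$ of each type, and put $B=eAe$ and $N=eJe$. Then $B/N\cong\prod_LE_L$ is a product of fields, of dimension at most $n$. Also $AeA+J=A$, so $AeA=A$. Inserting $AeA$ before, between and after the factors of $J^u$ gives
$$J^u=AN^uA\qquad(u\ge1).\tag{4}$$

**Step 2: the list.** Subalgebras of $B$ are taken to contain its identity $e$. Let $C_0$ consist of $eXe$ for $O(\log(n/\varepsilon))$ new $J$-uniform elements $X$.

There are $\dim B/N\le n$ homomorphisms $B/N\to\Omega$ of $F$-algebras, and two distinct ones agree on a uniform element with probability at most $1/2$. So w.h.p. $C_0$ separates them all. The subalgebra $B_0$ generated by $C_0$ then maps onto $B/N$, because a proper subalgebra of $B/N$ has fewer homomorphisms to $\Omega$.

Take new samples $y_1,\dots,y_t$ of (1). Let $C_1$ consist of $C_0$ and the coordinates of the $ey_ie$, and let $B_1$ be the subalgebra it generates. For $c\in C_1$, let $g_c$ be the product of the distinct irreducible factors of the characteristic polynomial of $c$. Output
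$$G=\{cc'-c'c:c,c'\in C_1\}\cup\{e\,g_c(c):c\in C_1\}.$$

**Step 3: correctness.** The elements $e\,g_c(c)$ are nilpotent, and $B/N$ is a product of fields. So $G\subseteq N$ and $I\subseteq J$.

The quotient of $B_1$ by the ideal generated by $G$ is commutative and is generated by roots of separable polynomials. It therefore has no nonzero nilpotent elements. Hence $B_1\cap N\subseteq I$.

For the analysis, choose a subspace $D\subseteq B_0$ with $B=D\oplus N$, depending only on $C_0$. Let $\pi:B\to N$ be the projection along $D$. Then $\pi(e\,y(\xi)\,e)$ is a family for $N$, and the $\pi(ey_ie)$ are independent samples of it. Their coordinates have the form $\pi(c)$ with $c\in C_1$. Since $\pi(c)\in c+D$, these coordinates lie in $B_1\cap N\subseteq I$. Lemma 4 now gives $N^t\subseteq I$ w.h.p., and (4) gives $J^t\subseteq I$.

Finally, let $H$ be the annihilator of $Z$. It is an ideal not containing $J$, so by (4) it does not contain $N$. W.h.p. the sample $\pi(ey_1e)$ lies outside $H_K$. One of its coordinates then lies in $I\setminus H$. ∎

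## 7. Composition series

Splitting off one submodule at a time could lose a factor of $n$, so we need a balanced splitting.

**Proposition 12.** In $\tilde O(kn^\omega+n\log q)$ operations one can compute, w.h.p., a chain of submodules from $0$ to $V$ in which every factor is simple or has dimension at most $n/2$.

*Proof.* Call a factor *large* if its dimension exceeds $n/2$. A chain has at most one large factor. We start with $0\subset V$ and repeatedly refine the large factor, which we call $W$. We stop if no large factor remains.

If an ideal $I$ is generated by a list $G$ of length $\tilde O(1)$, and $U$ is a submodule of a subquotient of $V$, then $UI=(UG)A$ is computed by one spin. The same holds on the left for dual modules.

**Stage 1: arrange that $WJ^t=0$.** Let $I_0=AG_0A$ be given by Lemma 11. Suppose $I_j=AG_jA$ has been constructed. Multiplying copies of (1) and generic linear combinations of $G_j$ gives a family for $I_j^2=AG_jAG_jA$. Let $G_{j+1}$ consist of the coordinates of $t$ samples of this family, and put $I_{j+1}=AG_{j+1}A$. By Lemma 4, w.h.p.
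$$I_j^{2t}\subseteq I_{j+1}\subseteq I_j^2.$$
For $h=\lceil\log_2n\rceil$ we have $I_h\subseteq J^{2^h}=0$.

Now run through $j=h-1,\dots,0$. At the start of step $j$ we have $WI_{j+1}=0$. Refine $W$ by the chain
$$W\supseteq WI_j\supseteq WI_j^2\supseteq\dots\supseteq WI_j^{2t}=0.$$
This takes at most $2t$ spins, and every new factor is annihilated by $I_j$. At the end the large factor is annihilated by $I_0$, hence by $J^t$.

**Stage 2: lower the exponent.** Suppose $W=U/U'$ is large and $WJ^u=0$, where $1\le u\le t$. We refine $W$ so that any large factor is either simple or annihilated by $J^{u-1}$. The binary search used here resembles one in Schudy's algorithm for strongly connected components [Sc].

Since $U=\bigoplus_jUe_j$, it has a basis $v_1,\dots,v_d$ with each vector in some $Ve_j$. The reduced echelon basis, in coordinates adapted to the $e_j$, is such a basis. Put
$$U_i=U'+v_1A+\dots+v_iA.$$
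By binary search, using $O(\log n)$ spins, find the least $i$ with $\dim U_i/U'>n/2$. Neither $U_{i-1}/U'$ nor $U/U_i$ is large.

The middle factor $W_1=U_i/U_{i-1}$ is a nonzero quotient of $e_jA$ for a primitive idempotent $e_j$. So $W_1/W_1J$ is simple. Equivalently, the elements of the left module $W_1^*$ that are annihilated by $J$ form the simple submodule $(W_1J)^\perp$.

To find this submodule, set $Z=W_1^*$. Draw a new ideal $I$ from Lemma 11. If $IZ\ne0$, replace $Z$ by $IZ$ and repeat; otherwise stop. Since each $I$ lies in $J$ and $J^uW_1^*=0$, there are at most $u$ draws. Each draw is independent of the current $Z$, so w.h.p. we stop only when $JZ=0$. As $Z\ne0$, we then have $Z=(W_1J)^\perp$.

Insert $U_{i-1}$, $U_i$ and the preimage of $W_1J=Z^\perp$ into the chain. The factor $W_1/W_1J$ is simple, and $W_1J$ is annihilated by $J^{u-1}$. If $W_1J$ is large, repeat Stage 2 with it. Otherwise stop.

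Stage 2 runs at most $t$ times. Altogether we use $\tilde O(1)$ spins, samples and calls to Lemma 11, which gives the stated cost. ∎

**Proof of Theorem 1.** Apply Proposition 12, and recurse on each factor of dimension between $2$ and $n/2$, using the $k$ induced matrices. The recursion has depth $O(\log n)$. At each depth the dimensions $n_i$ sum to at most $n$, so
$$\sum_i(kn_i^\omega+n_i\log q)\le kn^\omega+n\log q.$$
The changes of basis at one depth form a single block diagonal matrix. Thus w.h.p. we obtain a composition series in $\tilde O(kn^\omega+n\log q)$ operations.

It remains to certify the answer. First check that the generators are block triangular in the new basis. Then apply Norton's test [HR] to each factor $W$ of dimension at least $2$, as follows.

Use Theorem 2, for the algebra induced on $W$, to draw $O(\log(n/\varepsilon))$ elements. Look for one, $X$, whose characteristic polynomial has an irreducible factor $f$ of multiplicity one. Take nonzero vectors $v$ and $v^*$ in the $f$-primary components of $X$ on $W$ and on $W^*$. Accept $W$ if $v$ spins to $W$ and $v^*$ spins to $W^*$.

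*An accepted factor is simple.* Both primary components are simple $F[X]$-modules. Suppose $U$ is a proper nonzero submodule of $W$. Then $f$ divides the characteristic polynomial of $X$ on $U$ or on $W/U$. In the first case $v\in U$, and in the second $v^*\in U^\perp$. Either way one of the spins is proper, and $W$ is not accepted. This argument uses only that $X$ lies in the induced algebra, which holds for all random choices.

*A simple factor is accepted w.h.p.* Its induced algebra is $\mathrm{Mat}_a(E)$ for a finite extension $E$ of $F$, acting on $W\cong E^a$. The elements drawn are uniform in this algebra. By Lemma 9(i) a suitable $X$ is found w.h.p., and then both spins give the whole space.

Certifying all the factors fits within the same cost bound. Choose $\varepsilon=n^{-O(1)}$ so that a complete run succeeds within that bound with probability at least $1/2$. Restart whenever a check fails or the bound is exceeded. The output is always correct, and the expected number of runs is at most two. ∎
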